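\documentclass[oneside,reqno,11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\len}{length}
\numberwithin{equation}{section}

\begin{document}

\title[Bounded representations and obstructed Lagrangians]{Bounded representations of deformed preprojective algebras and rigidity of obstructed Lagrangians}
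\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The bulk-deformed Maurer-Cartan algebra of a nodal union of Lagrangian spheres is a deformed preprojective algebra. For a generic parameter it has no finite-dimensional representation, so the Lagrangian is obstructed in every rank. We show that this algebra nevertheless decides a geometric question. Let $\bL$ be a graded nodal Lagrangian in a closed symplectic four-manifold with $c_1=0$, and deform the symplectic form in a direction with periods $\lambda$. The neighborhoods of $\bL$ remain heavy if and only if the deformed preprojective algebra with parameter $\lambda$ has a nonzero representation by bounded operators on a Hilbert space. This happens exactly when the quiver is wild or $\lambda$ vanishes on a root. For wild quivers, heaviness survives every $C^0$-small change of the symplectic form.

We also show that Ma\~n\'e's critical value is the exact threshold for heaviness of a constant-field hyperbolic disc bundle with a graded embedding in such a manifold. As an application, every K3 surface with an irrational K\"ahler class contains minimal heavy sets foliated by dense Lagrangian leaves, although for a generic class it contains no closed graded Lagrangian.
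\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Deformed preprojective algebras encode the moment map equations of quiver varieties, and they have recently been found to encode obstructions in Lagrangian Floer theory as well. In this paper we relate their representations by bounded operators to symplectic rigidity.

\begin{defn}
Let $Q$ be a finite quiver with vertex set $I$, and let $\bar Q$ be obtained by adding a reverse arrow $\bar a$ for each arrow $a$. For $\lambda\in\C^I$, the deformed preprojective algebra of Crawley-Boevey and Holland \cite{CBH98} is
\[
\Pi(Q)^\lambda=\C\bar Q\Big/\Big\langle\sum_{a\in Q_1}[a,\bar a]-\sum_{v\in I}\lambda_ve_v\Big\rangle .
\]
A \emph{bounded representation} is a representation with a Hilbert space at each vertex and a bounded operator at each arrow. The operators $a$ and $\bar a$ need not be adjoint.
\end{defn}

Hong, Lau and Tan \cite{HLT26} identified $\Pi(Q)^\lambda$ with the localized mirror of a nodal union $\bL$ of Lagrangian spheres after a bulk deformation. Here $Q$ is the dual graph of $\bL$, and $\lambda$ records the periods of the bulk class. The multiplicative analogue had appeared in the wrapped Floer theory of plumbings \cite{EL19}.

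For generic $\lambda$, taking traces shows that $\Pi(Q)^\lambda$ has no nonzero finite-dimensional representation. Thus $\bL$ carries no unobstructed brane of finite rank, and its mirror is a noncommutative space without points. It is natural to ask whether such a mirror still says anything about the ambient symplectic manifold $(X,\omega)$.

A bulk class of degree two is a formal variation of the complexified symplectic class. We make the question geometric by varying the symplectic form itself, replacing $\omega$ by $\omega+s\sigma$ for a closed two-form $\sigma$. Then $\bL$ is in general no longer Lagrangian, and we ask whether its neighborhoods are \emph{heavy} in the sense of Entov and Polterovich \cite{EP09}. Heavy sets are stably non-displaceable. By Mak-Sun-Varolgunes \cite{MSV24}, they are exactly the compact sets whose relative symplectic cohomology over the Novikov field is nonzero.

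\begin{example}
Let $\lambda\ne0$. For a sphere with one node, the mirror is the Weyl algebra, with relation $[x,y]=\lambda$. For a sphere with two nodes, the relation is
\[
[x_1,y_1]+[x_2,y_2]=\lambda .
\]
Both algebras are nonzero, and neither has a finite-dimensional representation. The first relation has no solution in bounded operators, by the theorem of Wintner and Wielandt, while the second does \cite{Hal54}. We will see that a small neighborhood of the first sphere ceases to be heavy as soon as the sphere acquires symplectic area. Each neighborhood of the second stays heavy.
\end{example}

We call a connected quiver \emph{tame} if it is Dynkin or extended Dynkin, and \emph{wild} otherwise. Our main result holds for every direction of deformation, and allows components of any genus.

\begin{thm}[see Theorem \ref{thm:main} for the precise statement]\label{thm:intro}
Let $\bL=\bigcup_vL_v$ be a graded nodal Lagrangian with quiver $Q$ in a closed symplectic four-manifold $(X,\omega)$ with $c_1=0$. Let $\sigma$ be a closed two-form, and put $\lambda_v=\int_{L_v}\sigma$. The following are equivalent.
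\begin{enumerate}
\item Each compact neighborhood of $\bL$ is heavy in $(X,\omega+s\sigma)$ for all sufficiently small $s$.
\item $\Pi(Q)^\lambda$ has a nonzero bounded representation.
\item $Q$ is wild, or $\lambda\cdot\alpha=0$ for some root $\alpha$.
\end{enumerate}
If $Q$ is wild, each compact neighborhood of $\bL$ is heavy for all symplectic forms sufficiently $C^0$-close to $\omega$.
\end{thm}

Neither finite-dimensional nor arbitrary representations would give the right answer in (2). The former miss the rigidity in wild type, and the latter predict rigidity in affine type where there is none. Note also that the last assertion applies to simply connected trees of spheres, even when all the spheres acquire positive area.

The closest earlier results concern open manifolds. Ritter \cite{Rit10} proved that the symplectic cohomology of an ADE plumbing vanishes after a generic non-exact deformation. For twisted cotangent bundles, Cieliebak-Frauenfelder-Paternain \cite{CFP10} related non-displaceability to Ma\~n\'e's critical value; see also \cite{BR20,GM23}. Deformations of affine plumbings and of neighborhoods of Kodaira fibers are considered in \cite{Ryd26,Lek26}. Sun \cite{Sun26} studies symplectic cohomology with support under aspherical perturbations, whereas ours typically have nonzero periods on spheres. On the algebraic side, the equivalence of (2) and (3) has a precursor in the theorem of Bart-Ehrhardt-Silbermann \cite{BES94} that five nonzero bounded idempotents can sum to zero, while four cannot.

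To prove heaviness in the wild case, we find a Lagrangian surface $\Sigma$ of genus at least two near $\bL$. After the deformation, Floer half-cylinders with boundary on $\Sigma$ no longer satisfy a topological energy bound. One cannot repair this by lifting to a universal cover as in \cite{CFP10}, since $X$ may be simply connected. Instead we combine the linear isoperimetric inequality of $\Sigma$ with a reverse isoperimetric inequality, in the manner of Groman-Solomon \cite{GS14} and Duval \cite{Duv16}. The two constants match, which gives a sharp statement.

\begin{thm}[Theorem \ref{thm:mane}]
Let $\Sigma$ be a closed oriented hyperbolic surface, and let $0<b<R$. Suppose that the disc bundle $\{|p|\le R\}\subset T^*\Sigma$, with constant magnetic field $b$, has a graded symplectic embedding in a closed four-manifold. Then $\{|p|\le a\}$ is heavy if and only if $a\ge b$.
\end{thm}

For a generic K\"ahler class, a K3 surface has no closed graded Lagrangian \cite{EV21}. For symplectic tori, Fukaya \cite{Fuk98} proposed to use Lagrangian foliations as branes, with noncommutative mirrors. We show that K3 surfaces contain Lagrangian foliations of hyperbolic type which are Floer-theoretically nontrivial.

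\begin{thm}[Theorem \ref{thm:K3}]
For each $g\ge2$, every K3 surface with an irrational K\"ahler class contains a heavy hypersurface which is diffeomorphic to the unit tangent bundle of a surface of genus $g$ and is foliated by dense Lagrangian leaves. All its proper closed subsets are displaceable.
\end{thm}

Hypersurfaces of flat type without closed characteristics were found in K3 surfaces by Usher \cite{Ush12}.

Theorem \ref{thm:intro} compares non-vanishing on the two sides. We do not construct an equivalence between a category of branes and the category of bounded representations. In the non-heavy case we do not prove stable displaceability.

The paper is organized as follows. Section \ref{sec:review} reviews nodal Lagrangians and heavy sets. Section \ref{sec:alg} determines when bounded representations exist. Section \ref{sec:heavy} gives a criterion for heaviness, and Section \ref{sec:rot} gives a criterion for its failure and applies it to tame plumbings. Section \ref{sec:main} combines these results, and Section \ref{sec:K3} treats magnetic disc bundles and K3 surfaces.

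\subsubsection*{Notations}
We normalize $d^c$ by $dd^cf=\Delta f\,dx\wedge dy$ on $\C$, and Hamiltonian vector fields by $dH=\omega(\cdot,X_H)$. For a closed oriented Riemannian surface $\Sigma$, we write $\pi:T^*\Sigma\to\Sigma$ for the projection, $D_a=\{|p|\le a\}$, and $\omega_\can=\sum dq_i\wedge dp_i$.

\section{Review on nodal Lagrangians and heavy sets}\label{sec:review}

Throughout, $(X,\omega)$ is a closed connected symplectic four-manifold.

\subsection{Graded nodal Lagrangians}
A \emph{graded open set} is a nonempty open set $U\subset X$ with a homotopy class $\Theta$ of trivializations of its canonical bundle, such that $\Theta$ extends over every disc in $X$ with boundary in $U$. Maslov indices of discs and of contractible orbits can then be computed using $\Theta$. The notion is stable under deformation of $\omega$.

If a graded open set exists, then $c_1$ vanishes on $\pi_2(X)$. If $c_1(X)=0$, a global trivialization grades every open set. We need only the local hypothesis.

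\begin{defn}
A \emph{graded nodal Lagrangian} is a connected union $\bL=\bigcup_{v\in I}L_v$ of immersed closed connected Lagrangian surfaces in a graded open set, with only transverse double points, together with a grading \cite{Sei00} for which every immersed generator has degree one. Its quiver $Q$ has vertex set $I$, one arrow for each double point, and $g_v$ further loops at $v$, where $g_v$ is the genus of the domain of $L_v$.
\end{defn}

The grading orients each $L_v$. The second homology of a regular neighborhood of $\bL$ is $\Z^I$, and the intersection form is the negative of the symmetric form $(\ ,\ )$ of $Q$. We count the quiver $\widetilde A_0$ with one vertex and one loop as extended Dynkin. The roots of a tame quiver are the images of the simple roots at loop-free vertices under the Weyl group, together with the nonzero multiples of the minimal imaginary root $\delta$ in the extended Dynkin case.

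Examples come from a holomorphic symplectic surface $(S,\Omega)$. A two-form of positive square whose wedge product with the symplectic form vanishes is the imaginary part of a complex volume form for a compatible almost complex structure, and so determines a class $\Theta$. In particular, $\im\Omega$ determines $\Theta$ simultaneously for all symplectic forms
\begin{equation}\label{eq:forms}
\pm(r\re\Omega+\kappa),\qquad r\in\R,\quad \kappa\ \text{a closed semipositive $(1,1)$-form}.
\end{equation}
For a K\"ahler form, $\Theta$ is the class of $\Omega$. For $\re\Omega$, holomorphic curves are Lagrangians of constant phase, and their transverse intersections have degree one. Thus every connected nodal curve in a K3 surface is a graded nodal Lagrangian.

\begin{lemma}\label{lem:normal}
Let $C\subset S$ be a compact nodal curve with an orientation-preserving homeomorphism to $\bL$. Then there is a symplectomorphism from a neighborhood of $\bL$ to a neighborhood of $C$ in $(S,\re\Omega)$ which takes $\bL$ to $C$ and preserves $\Theta$. If a graded Lagrangian disc meets $\bL$ transversally at one smooth point, in degree one, its germ there can be taken to a holomorphic disc.
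\end{lemma}

\begin{proof}
At a node, the symplectic form pairs the tangent planes of the two branches. The sign of the determinant of this pairing is fixed by the parity of the degree. Hence we can choose a diffeomorphism of the normalizations which is induced near each node by a local symplectomorphism. The same applies at the intersection with the extra disc. Weinstein's neighborhood theorem extends this map along the branches.

The ratio of the two trivializations has a logarithm on each branch, given by the difference of the gradings. These logarithms agree at the nodes because the degrees do. So the ratio is null-homotopic.
\end{proof}

\subsection{Spectral invariants}
Assume that $c_1$ vanishes on $\pi_2(X)$, and fix any coefficient field. Hamiltonian Floer homology is defined as in \cite{HS95}. The action of an orbit $x$ with capping $\bar x$ is
\[
\cA_H(\bar x)=\int_0^1H(t,x(t))\,dt-\int_{\bar x}\omega ,
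\]
and cappings of equal area are identified. For nondegenerate $H$, the spectral invariant $c(H)$ is the infimum, over Floer cycles representing the PSS image of $[X]$, of the largest action in the cycle. It is monotone in $H$ and commutes with adding constants, so it extends by continuity to all $H$ \cite[Chapter 12]{MS12}.

For nondegenerate $H$ the infimum is attained \cite{Ush08}. The generators in the degree of $[X]$ have Conley-Zehnder index $\pm2$, and this index differs from the mean index by at most $2$. Therefore
\begin{equation}\label{eq:carrier}
c(H)=\cA_H(\bar x)\quad\text{for an orbit $x$ whose mean index lies in $[-4,4]$.}
\end{equation}
The mean index is independent of the capping, and is continuous under smooth convergence of Hamiltonians and orbits.

For a function $H$ on $X$, put $\zeta(H)=\lim_{k\to\infty}c(kH)/k$. This functional is monotone, positively homogeneous, commutes with adding constants, and is subadditive on Poisson-commuting functions. A compact set $K$ is \emph{heavy} if $\zeta(H)\ge\min_KH$ for every $H$. Heaviness is invariant under symplectomorphisms and passes to larger sets \cite{EP09}.

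\section{Bounded representations of deformed preprojective algebras}\label{sec:alg}

\begin{thm}\label{thm:alg}
Let $Q$ be connected and $\lambda\in\R^I$. Then $\Pi(Q)^\lambda$ has a nonzero bounded representation if and only if $Q$ is wild or $\lambda$ vanishes on a root.
\end{thm}

If $\lambda$ vanishes on a positive root, an indecomposable representation of $Q$ of that dimension extends to $\Pi(Q)^\lambda$ \cite[Theorem 3.3]{CB01}. The two lemmas below prove the rest.

\begin{lemma}
If $Q$ is wild, then $\Pi(Q)^\lambda$ has a nonzero bounded representation for every $\lambda$.
\end{lemma}

\begin{proof}
The adjacency matrix of $\bar Q$ has spectral radius greater than $2$. By Perron-Frobenius there is a positive integer vector $\alpha$ with $(\alpha,e_v)<0$ for all $v$. For such $\alpha$, a general representation $M=(M_v,x_a)$ of $Q$ has $\End(M)=\C$ \cite{Kac80,KR86}. Hence $\dim\Ext^1(M,M)=1-(\alpha,\alpha)/2\ge2$.

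Put
\[
E=\bigoplus_a\Hom(M_{t(a)},M_{h(a)}),\quad E^*=\bigoplus_a\Hom(M_{h(a)},M_{t(a)}),\quad \mathfrak g=\bigoplus_v\End(M_v).
\]
The map $D:E^*\to\mathfrak g$, $y\mapsto\sum_a[x_a,y_a]$, is the transpose of a map with kernel $\End(M)$ and cokernel $\Ext^1(M,M)$. So its image is the subspace $\mathfrak g_0$ of total trace zero, and its kernel has dimension at least two. Choose $\xi_1,\xi_2\in E$ and $\eta_1,\eta_2\in\ker D$ which are dual under the trace pairing, and a right inverse $j:\mathfrak g_0\to E^*$ of $D$.

Let $\cB$ be the algebra of bounded operators on $\ell^2$, and let $S_1,S_2\in\cB$ be isometries with orthogonal ranges. The map $W\mapsto S_1WS_1^*+S_2WS_2^*$ has norm one. So for each $T\in\cB$ there is a unique $W$, depending boundedly on $T$, with
\[
T=S_1WS_1^*+S_2WS_2^*-2W=[S_1,WS_1^*]+[S_2,WS_2^*].
\]
Put $\eta(T)=\eta_1\otimes WS_1^*+\eta_2\otimes WS_2^*$.

Now let the arrows of $Q$ act on the spaces $M_v\otimes\ell^2$ by
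\[
x\otimes1+\varepsilon(\xi_1\otimes S_1+\xi_2\otimes S_2).
\]
The associated commutator map $E^*\otimes\cB\to\mathfrak g\otimes\cB$ has the form $D+\varepsilon D'$. By construction, the partial trace $\mathfrak g\otimes\cB\to\cB$ sends $D'\eta(T)$ to $T$. For $g\in\mathfrak g_0\otimes\cB$ we have
\[
(D+\varepsilon D')\big(j(g)+\varepsilon^{-1}\eta(T)\big)=g+D'\eta(T)+\varepsilon D'j(g).
\]
At $\varepsilon=0$, the right side is a triangular isomorphism of Banach spaces $(\mathfrak g_0\otimes\cB)\oplus\cB\to\mathfrak g\otimes\cB$. It remains an isomorphism for small $\varepsilon$. Thus $D+\varepsilon D'$ is onto for small $\varepsilon\ne0$, and a preimage of $\sum\lambda_ve_v$ defines the action of the reverse arrows.
\end{proof}

Suppose that $Q$ is tame and that $\lambda\in\R^I$ vanishes on no root. Then one of $\pm\lambda$ lies in the Tits cone, which is all of $\R^I$ in the Dynkin case and contains $\{\lambda\cdot\delta>0\}$ in the extended Dynkin case. Hence
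\begin{equation}\label{eq:dominant}
\text{one of $\pm\lambda$ is conjugate under the Weyl group to a vector with positive entries.}
\end{equation}

\begin{lemma}
If $Q$ is tame and $\lambda\in\R^I$ vanishes on no root, every bounded representation of $\Pi(Q)^\lambda$ is zero.
\end{lemma}

\begin{proof}
At a loop-free vertex $v$ with $\lambda_v\ne0$, the relation exhibits the space at $v$ as the image of a bounded idempotent on the sum of the neighboring spaces. The reflection equivalence of \cite[Theorem 5.1]{CBH98} replaces this image by the kernel, so it preserves bounded representations. We may also change the sign of $\lambda$ by changing the signs of the reverse arrows. By \eqref{eq:dominant}, we may assume that all $\lambda_v$ are positive.

Take a nonzero vector at some vertex, and let $F_n$ be the span of its images under paths of length at most $n$. The associated graded algebra of $\Pi(Q)^\lambda$ is a quotient of $\Pi(Q)^0$, which has at most quadratic growth \cite{CBH98}. Thus $\dim F_n=O(n^2)$.

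Let $P$ be the orthogonal projection onto $F_n$. It commutes with the $e_v$, and
\[
\sum_v\lambda_v\dim e_vF_n=\sum_a\tr P[a,\bar a]P=\sum_a\tr\big(Pa(1-P)\bar aP-P\bar a(1-P)aP\big).
\]
The operators $(1-P)aP$ and $(1-P)\bar aP$ have rank at most $\dim F_{n+1}-\dim F_n$, and their norms are bounded independently of $n$. So $\dim F_n\le K(\dim F_{n+1}-\dim F_n)$ for a constant $K$. This forces exponential growth, a contradiction.
\end{proof}

\section{Heaviness via isoperimetric inequalities}\label{sec:heavy}

Let $\Sigma$ be a closed connected oriented surface with a real-analytic metric, and let $\sigma$ be a two-form on $\Sigma$. Put $\omega_\sigma=\omega_\can+\pi^*\sigma$. The class $\Theta$ on $(T^*\Sigma,\omega_\can)$ for which the zero section is graded deforms to $\omega_\sigma$. We call a symplectic embedding $(D_R,\omega_\sigma)\subset(X,\omega)$ \emph{graded} if this class makes its interior a graded open set. No assumption is made on $\pi_1(\Sigma)\to\pi_1(X)$.

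\begin{prop}\label{prop:heavy}
Let $(D_R,\omega_\sigma)\subset(X,\omega)$ be a graded embedding. Suppose that $0\le b<R$, and that
\begin{equation}\label{eq:iso}
\Big|\int_\Delta\sigma\Big|\le b\len(\partial\Delta)
\end{equation}
for every smooth map of a disc $\Delta\to\Sigma$. Then $D_a$ is heavy for $b\le a\le R$.
\end{prop}

\begin{proof}
Since $\min_{D_a}H$ is continuous in $a$, it suffices to treat $b<a<R$. Fix $a'$ with $b<a'<a$.

\smallskip\noindent\emph{Step 1: the almost complex structure.}
Near the zero section, $T^*\Sigma$ has the adapted complex structure $J_1$ of \cite{GS91,LS91}. For each unit speed geodesic $\gamma$, the map $x+iy\mapsto(\gamma(x),y\dot\gamma(x))$ is $J_1$-holomorphic. The function $|p|$ is plurisubharmonic, and $dd^c|p|^2=2\omega_\can$.

Let $J_m$ be the image of $J_1$ under fiberwise multiplication by $m$. For large $m$ it is defined on $D_R$, and there
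\[
dd^c|p|^2=2m\,\omega_\can,\qquad |\pi^*\sigma(v,J_mv)|=O(1/m)\,\omega_\can(v,J_mv).
\]
Fix $m\ge a$ so large that
\begin{equation}\label{eq:tame}
\omega_\can(v,J_mv)\le\frac a{a'}\,\omega(v,J_mv).
\end{equation}

Let $J$ be an $\omega$-tame almost complex structure on $X$ which equals $J_m$ near $D_a$ and is generic elsewhere. By Stokes' theorem for $\omega_\can$, no nonconstant $J$-holomorphic sphere, or disc with boundary on $\Sigma$, stays in the region where $J$ is prescribed. So all simple spheres and discs are regular. As the embedding is graded, their moduli spaces have dimensions $-2$ and $-1$, and are empty. The image of a nonconstant disc with totally real boundary contains a somewhere injective one \cite{Laz00}. Hence there are no nonconstant $J$-holomorphic spheres or discs at all.

\smallskip\noindent\emph{Step 2: a reverse isoperimetric inequality.}
Let $H$ be a function on $X$ which equals a constant $h$ near $D_a$. Suppose that $u:[-1,0]\times S^1\to X$ solves
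\[
\partial_\tau u+J(\partial_tu-X_H)=0
\]
and that $\ell=u(0,\cdot)$ is a loop in $\Sigma$. Put $e=\omega(\partial_\tau u,J\partial_\tau u)$. We claim that
\begin{equation}\label{eq:reverse}
\len(\ell)\le1+\frac1{a'}\iint e\,d\tau\,dt .
\end{equation}

Define $\varphi:X\to[0,1]$ by
\[
\varphi=\frac1m\Big(|p|-\frac{|p|^2}{2a}\Big)\ \text{ on }D_a,\qquad \varphi=\frac a{2m}\ \text{ elsewhere}.
\]
It is $C^{1,1}$ across $\partial D_a$, and $dd^c\varphi\ge-\omega_\can/a$ on $D_a$. The map $u$ is $J_m$-holomorphic near $u^{-1}(D_a)$, and $\varphi\circ u$ is locally constant off this set. By \eqref{eq:tame}, the Laplacian of $\varphi\circ u$ is at least $-e/a'$ as a distribution.

Put $f(\tau)=\int\varphi(u(-\tau,t))\,dt$ for $0\le\tau\le1$. Then $f(0)=0$ and $f(1)\le1$. On the boundary we have $\partial_\tau u=-J_m\dot\ell$, so $|p|(u(-\tau,t))=m\tau|\dot\ell(t)|+O(\tau^2)$. Hence $f'(0)=\len(\ell)$. Integrating the inequality $f''(\tau)\ge-\frac1{a'}\int e(-\tau,t)\,dt$ twice proves \eqref{eq:reverse}.

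\smallskip\noindent\emph{Step 3: a functional on the Floer complex.}
We adapt the construction of Albers \cite{Alb05}. Let $H'$ be a nondegenerate time-dependent Hamiltonian with $|H'-H|<1/2$. On $(-\infty,0]\times S^1$, choose Floer data $(H_\tau,J_\tau)$ with the following properties. They equal $(H,J)$ for $\tau\ge-1$, they are regular data for $H'$ for $\tau\le-2$, and they are generic in between, with $\int\max|\partial_\tau H_\tau|\,d\tau\le1$.

For a capped orbit $\bar x$ of $H'$, consider the solutions $u$ of Floer's equation such that
\begin{itemize}
\item $u$ converges to $x$ as $\tau\to-\infty$;
\item $\ell=u(0,\cdot)$ is a contractible loop in $\Sigma$, and $\ell(0)$ is a fixed point of $\Sigma$;
\item the capping $\bar x\#u$ of $\ell$ has the same area as a disc $\Delta$ in $\Sigma$ bounded by $\ell$.
\end{itemize}
By \eqref{eq:iso}, the last condition is independent of $\Delta$. The energy identity, \eqref{eq:iso} and \eqref{eq:reverse} give
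\[
E(u)\le\cA_{H'}(\bar x)-h+\int_\Delta\sigma+1\le\cA_{H'}(\bar x)-h+1+b+\frac b{a'}E(u),
\]
that is,
\begin{equation}\label{eq:energy}
0\le\Big(1-\frac b{a'}\Big)E(u)\le\cA_{H'}(\bar x)-h+1+b.
\end{equation}

This is the energy bound needed for Gromov-Floer compactness. The analysis at the boundary is the usual one, since near $\Sigma$ the structure $J$ is compatible with $\omega_\can$, for which $\Sigma$ is Lagrangian. By Step 1 there is no bubbling over $\tau\ge-1$. Elsewhere, bubbling of spheres of Chern number zero has codimension two, as in \cite{HS95}. A spin structure on $\Sigma$ orients the moduli spaces.

For $\bar x$ in the degree of $[X]$, the moduli space is therefore a finite set. Let $\Phi(\bar x)$ be its signed count. By \eqref{eq:energy},
\begin{equation}\label{eq:vanish}
\Phi(\bar x)=0\quad\text{whenever}\quad\cA_{H'}(\bar x)<h-1-b.
\end{equation}
So $\Phi$ extends to Novikov chains. The ends of the one-dimensional moduli spaces are breakings at $-\infty$, so $\Phi$ vanishes on boundaries.

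To evaluate $\Phi$ on the PSS cycle of $[X]$, glue the PSS planes to our half-cylinders. This gives a count of solutions on a disc. Scale the Hamiltonian term to zero and deform the almost complex structure to $J$, keeping it equal to $J$ on the boundary collar. The Hamiltonian on the collar stays constant near $D_a$, so Step 2 bounds the energy throughout this homotopy. At the end the only solution is the constant disc, which is regular. Thus $\Phi$ takes the value $\pm1$ on every cycle representing $[X]$.

\smallskip\noindent\emph{Step 4: conclusion.}
By \eqref{eq:vanish}, we have $c(H')\ge h-1-b$, and hence $c(H)\ge h-2-b$. Applying this to $kH$ gives $\zeta(H)\ge h$. An arbitrary function $G$ lies above such an $H$ with $h$ as close to $\min_{D_a}G$ as we wish. So $D_a$ is heavy.
\end{proof}

\begin{cor}\label{cor:stable}
Let $\Sigma\subset(X,\omega)$ be a closed connected embedded graded Lagrangian, and let $N$ be a compact neighborhood of $\Sigma$.
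\begin{enumerate}
\item If $\Sigma$ has genus at least two, $N$ is heavy for every symplectic form $\omega'$ sufficiently $C^0$-close to $\omega$.
\item If $\sigma$ is a closed two-form on $X$ with $\int_\Sigma\sigma=0$, then $N$ is heavy for $\omega'=\omega+s\sigma$ for all small $s$.
\end{enumerate}
\end{cor}

\begin{proof}
Choose a Weinstein neighborhood $D_{2R}\subset N$, and put $\sigma'=\omega'|_\Sigma$. The form $\omega'-\omega_{\sigma'}$ is $C^0$-small and pulls back to zero on $\Sigma$. The radial homotopy gives it a $C^0$-small primitive. Moser's argument then gives a graded embedding of $(D_R,\omega_{\sigma'})$ in $(N,\omega')$. By Proposition \ref{prop:heavy}, it suffices to check \eqref{eq:iso} for $\sigma'$ with a small constant.

In case (2), $\sigma'$ has a primitive of size $O(s)$. In case (1), use a hyperbolic metric, and write the lift of $\sigma'$ to the upper half-plane as $f\,dx\wedge dy/y^2$. The primitive $\big(\int_y^\infty f(x,r)r^{-2}\,dr\big)dx$ has hyperbolic norm at most $\sup|f|$.
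\end{proof}

\section{Rotating domains and tame plumbings}\label{sec:rot}

\subsection{A mean index criterion}
The following criterion belongs to a familiar line of index arguments; compare \cite{Rit10,Ish16}. It needs no exactness or contact-type hypothesis.

\begin{defn}
A symplectic manifold $U$ with a class $\Theta$ is \emph{rotating} if there are a constant $\nu\ne0$ and a smooth function $\mu:U\to(-\infty,m)$ such that
\begin{enumerate}
\item $\{\mu\le m'\}$ is compact for every $m'<m$;
\item for every $T>0$, each $T$-periodic orbit of $\mu$, constant or not, has mean index $\nu T$ with respect to $\Theta$.
\end{enumerate}
\end{defn}

This property is unchanged if the sign of the symplectic form is reversed.

\begin{prop}\label{prop:rot}
Let $U\subset X$ be a rotating graded open set. Then $\zeta(G)\le0$ for every function $G$ with compact support in $U$. In particular, no compact subset of $U$ is heavy.
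\end{prop}

\begin{proof}
Let $F_0$ be $m-\mu$ extended by zero. Since $G$ is bounded above by a positive multiple of $F_0$, it suffices to show that $\zeta(F_0)\le0$.

Given $\varepsilon>0$, let $F$ be a smooth function of $\mu$, extended by zero, such that $F=m-2\varepsilon-\mu$ where $\mu\le m-3\varepsilon$, $F=0$ where $\mu\ge m-\varepsilon$, and $0\le F\le\varepsilon$ in between. Then $F_0\le F+3\varepsilon$.

Fix $k_1>k_0>4/|\nu|$. For $k\ge k_0$, each contractible one-periodic orbit of $kF$ with mean index in $[-4,4]$ lies in $\{F\le\varepsilon\}$. By compactness, if $P$ is a sufficiently $C^\infty$-small time-dependent Hamiltonian, all such orbits of $kF+P$ with $k\in[k_0,k_1]$ lie in $\{F\le2\varepsilon\}$.

For generic $P$, Sard's theorem shows that $kF+P$ is nondegenerate for $k$ in an open set of full measure. On each interval of this set, the capped orbits form countably many smooth families. The derivative of the action along a family is $\int_0^1F(x(t))\,dt$.

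By \eqref{eq:carrier}, the Lipschitz function $k\mapsto c(kF+P)$ agrees at each such $k$ with the action of a family whose mean index at $k$ lies in $[-4,4]$. Two Lipschitz functions have the same derivative almost everywhere on the set where they agree. Hence the derivative of $c(kF+P)$ is at most $2\varepsilon$ almost everywhere. Integrating and letting $P\to0$, we obtain
\[
c(k_1F)-c(k_0F)\le2\varepsilon(k_1-k_0).
\]
Thus $\zeta(F)\le2\varepsilon$ and $\zeta(F_0)\le5\varepsilon$.
\end{proof}

Let $\kappa$ be a K\"ahler form on a holomorphic symplectic surface $(S,\Omega)$. We will obtain the index condition from the following property of a function $\mu$.
\begin{itemize}
\item[$(*)$] Each orbit of $\mu$ has a neighborhood with a Hamiltonian torus action by holomorphic isometries, on which $\mu$ is a function of the moment map. The element $\xi$ of the Lie algebra which equals $X_\mu$ along the orbit satisfies $\mathcal L_\xi\Omega=i\Omega$.
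\end{itemize}
Indeed, the linearized flow is then $d\exp(t\xi)\circ(1+tB)$ with $B^2=0$. The first factor is unitary, with determinant $e^{it}$ relative to $\Omega$. The second is unipotent and has bounded rotation. So a $T$-periodic orbit has mean index $T/\pi$, up to a universal sign.

\subsection{Holomorphic models}\label{subsec:models}
Every graded nodal Lagrangian with tame quiver is homeomorphic to one of the following curves $C\subset(S,\Omega)$.
\begin{itemize}
\item[(A)] For a Dynkin quiver, $S$ is the minimal resolution of $\C^2/\Gamma$, and $C$ is the exceptional curve.
\item[(B)] For an embedded torus and for $\widetilde D_4,\widetilde E_6,\widetilde E_7,\widetilde E_8$, take $d=1,2,3,4,6$ respectively. Let $S$ be the minimal resolution of the quotient of $E\times\C$ by a diagonal symplectic action of $\Z/d$, where $E$ is an elliptic curve. Let $y$ be the coordinate on $\C$.
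\item[(C)] For the remaining cases, start with the toric surface whose fan has rays $(j,1)$, $j\in\Z$. It has torus coordinates $(z,y)$ and symplectic form $\Omega=dy\wedge dz/z$. The divisor $y=0$ is an infinite chain of rational curves with coordinates $z/y^j$. Restrict to $|y|<1$, and let $k\ge1$.

For $\widetilde A_{k-1}$, divide by $z\mapsto y^kz$, and put $d=1$. For $\widetilde D_{k+4}$, divide by $z\mapsto y^{2k}z$ and $(z,y)\mapsto(z^{-1},-y)$, resolve the four $A_1$ points, and put $d=2$.
\end{itemize}
In cases (B) and (C), $w=y^d$ is an elliptic fibration whose fibers have class $\delta$. The curve $C$ is the reduced central fiber, and $w$ is a submersion away from $C$. In these cases we put
\[
\rho=|w|^2,\qquad\beta=\rho\,d\arg w,
\]
and we freely shrink $S$ to sublevel sets of $\rho$.

In all three cases, any positive numbers are the periods of a K\"ahler form near $C$. Indeed, positive integral combinations of discs transverse to the components of $C$ are ample near $C$, and we may take positive real combinations of the resulting forms.

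\begin{lemma}\label{lem:model}
In cases (B) and (C), prescribe positive periods. After shrinking $S$, there are a K\"ahler form $\eta$ with these periods, a function $\mu_\eta$ and a vector field $V$ such that
\begin{enumerate}
\item for every $s>0$, the function $s\mu_\eta+(d/s)\rho$ satisfies $(*)$ for the K\"ahler form $s\eta+s^{-1}d\beta$;
\item $\theta=\iota_V\re\Omega$ is a primitive of $\re\Omega$, and $0\le d\rho(V)\le K\rho$ for a constant $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (B), the holomorphic field $y\partial_y$ lifts to $S$ and scales $\Omega$ with weight one. Let $V$ and $\xi$ be the real fields generating the corresponding dilation and rotation. Average a K\"ahler form over the rotation to obtain $\eta$, and let $\mu_\eta$ be its moment map. This exists because $S$ is simply connected if $d>1$; for $d=1$ take a flat product form. The moment map for $d\beta$ is $\beta(\xi)=d\cdot\rho$, so both assertions hold.

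In case (C), $(z,y/z)$ are coordinates at a node of $C$. First modify the K\"ahler form so that it is flat and diagonal near this node. To do so, interpolate between a local potential vanishing to second order and a diagonal quadratic one. Use a radial cutoff $\chi(r)$ with $r\chi'$ and $r^2\chi''$ small, so that positivity is preserved.

After shrinking $S$, the flat region contains an annular piece $A=\{r_1\le|z|\le r_2\}$. The two-torus which rotates $z$ and $y$ acts on $A$. On the complement of $A$ there is a holomorphic field of weight one, generating a circle action, which equals
\[
y\partial_y\ \text{ near }|z|=r_2,\qquad y\partial_y+kz\partial_z\ \text{ near }|z|=r_1 .
\]
For $\widetilde A_{k-1}$ it is the toric field fixing $z/y^k$ on the cut-open chain. For $\widetilde D_{k+4}$ the complement has two components. On these we use the fields fixing $z$ and $z/y^k$, which commute with the respective involutions and lift to the resolution.

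Average the K\"ahler form over this circle action on the complement of $A$. This changes nothing near $\partial A$, so it defines a form $\eta$ on $S$. The components of the complement are simply connected, and there we let $\mu_\eta$ be a moment map.

On $A$, let $\mu_z,\mu_y$ be the moment maps of the two rotations. The function $\mu_z$ is strictly monotone in $|z|$ on $A\cap C$. After shrinking $S$, its values near the two ends of $A$ lie in disjoint intervals. We can therefore extend $\mu_\eta$ over $A$ in the form $\mu_y+G(\mu_z)$, where $G$ is affine of slopes $0$ and $k$ on these intervals. Rotation of $z$ preserves $\Omega$ and is annihilated by $\beta$. This gives (1).

Outside $A$, let $V$ be the dilation field. On $A$, write $y=y_1+iy_2$ and $z=e^{u+i\phi}$, so that $\re\Omega=dy_1\wedge du-dy_2\wedge d\phi$. Let $g(u)$ decrease from $1$ near $|z|=r_1$ to $0$ near $|z|=r_2$, and put
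\[
\theta=y_1\,du-y_2\,d\phi-k\,d(g(u)y_1).
\]
This matches the primitive already defined at both ends. Its dual field satisfies $dy_1(V)=(1-kg')y_1$ and $dy_2(V)=y_2$. Since $g'\le0$, assertion (2) follows.
\end{proof}

\subsection{Rotating neighborhoods of uniform size}
The point of the next proposition is that $N_1$ does not depend on $s$.

\begin{prop}\label{prop:tame}
Let $C\subset(S,\Omega)$ be one of the models above, and prescribe positive periods. There is a K\"ahler form $\eta$ near $C$ with these periods and the following property. Every neighborhood $N'$ of $C$ contains a neighborhood $N_1$ such that, for all small $s>0$, some open set $U$ with $N_1\subset U\subset N'$ is rotating for $\re\Omega+s\eta$. The same holds with $\Omega$ replaced by $-\Omega$.
\end{prop}

\begin{proof}
We join $\re\Omega+s\eta$ to a K\"ahler form by cohomologous forms of the type \eqref{eq:forms}, and control the Moser flow uniformly in $s$. Such a flow preserves the class $\Theta$. Nothing in the argument depends on the sign of $\Omega$.

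\smallskip\noindent\emph{Case (A).}
Let $\rho$ be the squared norm on $\C^2/\Gamma$. Let $V$ and $\xi$ be half the generators of scalar dilation and rotation, and put $\theta=\iota_V\re\Omega$. Choose $\eta$ invariant under $\xi$, with moment map $\mu_\eta$.

Choose $a$ with $\{\rho\le5a\}\subset N'$. Let $\chi$ be a convex function which is constant near $0$ and satisfies $\chi(\rho)=\rho$ for $\rho\ge a$. Put $\beta=\frac14d^c\chi(\rho)$. Then $d\beta$ is smooth and semipositive on $S$, and is the flat K\"ahler form on $\{\rho\ge a\}$. Consider
\[
\omega_t=\cos t\,\re\Omega+s\eta+\sin t\,d\beta,\qquad \iota_{Z_t}\omega_t=\sin t\,\theta-\cos t\,\beta,\qquad 0\le t\le\pi/2 .
\]

For $s=0$ and $\rho\ge a$, both $\omega_t$ and $\sin t\,\re\Omega-\cos t\,d\beta$ are K\"ahler forms of the flat hyperk\"ahler metric, for anticommuting complex structures. Moreover $\beta=\iota_Vd\beta$ there. So $Z_t$ is the image of the radial field $V$ under the third complex structure, and $d\rho(Z_t)=0$. For small $s$, it follows that $d\rho(Z_t)=O(s)$ on $\{a\le\rho\le5a\}$.

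The moment map of $\xi$ for $\omega_{\pi/2}$ is $\mu=s\mu_\eta+\frac14\rho\chi'(\rho)$, and it satisfies $(*)$. Let $U$ be the preimage of $\{4\mu<3a\}\cap\{\rho<5a\}$ under the Moser flow. For small $s$, it contains $N_1=\{\rho\le2a\}$ and lies in $N'$.

\smallskip\noindent\emph{Cases (B) and (C).}
Use the data of Lemma \ref{lem:model}, and work in a set $\{\rho\le\rho_0\}\subset N'$. Consider
\[
\omega_t=(1-t)\re\Omega+s\eta+\frac ts\,d\beta,\qquad \iota_{Z_t}\omega_t=\theta-\frac1s\beta,\qquad 0\le t\le1 .
\]
Put $f=2\eta\wedge d\beta/(\re\Omega)^2$. This function is bounded, and positive away from $C$.

We have $d\rho(Z_t)\,\omega_t^2=2\,d\rho\wedge\iota_{Z_t}\omega_t\wedge\omega_t$. The wedge product of $\re\Omega$ with any $(1,1)$-form vanishes. Since $\rho$ and $\beta$ come from the base of the fibration, we also have $d\rho\wedge d\beta=0$, $(d\beta)^2=0$ and $d\rho\wedge\beta=\rho\,d\beta$. Hence
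\[
d\rho(Z_t)=\frac{(1-t)\,d\rho(V)-\rho f+O(s)}{(1-t)^2+tf+O(s^2)} .
\]
As $s\to0$, this converges uniformly in $t$, and on compact sets disjoint from $C$, to a continuous function $h_t$. The limiting denominator is at least $\min(1/4,f/2)$. Together with Lemma \ref{lem:model}(2), this gives a constant $K>0$ with
\begin{equation}\label{eq:barrier}
-K\rho\le h_t\le\frac{K\rho}{1-t}.
\end{equation}

Choose $a$ with $3ae^{2K}<\rho_0$. For small $s$, we have $d\rho(Z_t)\ge-2K\rho$ on $\{3a\le\rho\le\rho_0\}$. So the backward Moser flow of $\{\rho\le3a\}$ exists down to $t=0$ and stays in $\{\rho<\rho_0\}$.

Next choose $\varepsilon'\in(0,1)$ such that $\varepsilon'h_t<a/2$ on $\{a/2\le\rho\le a\}$ for all $t$. Then choose $\varepsilon>0$ with $\varepsilon e^{2K/\varepsilon'}<a/2$, and put $N_1=\{\rho\le\varepsilon\}$. By \eqref{eq:barrier}, for small $s$ the forward flow of $N_1$ stays in $\{\rho<a/2\}$ until time $1-\varepsilon'$. In the remaining time it cannot cross $\{a/2\le\rho\le a\}$. So it ends in $\{\rho\le a\}$.

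Finally, the function $\mu=s\mu_\eta+(d/s)\rho$ satisfies $(*)$ for $\omega_1$, and $(s/d)\mu=\rho+O(s^2)$. Hence $\{(s/d)\mu<2a\}$ is rotating, contains $\{\rho\le a\}$, and lies in $\{\rho\le3a\}$. Its preimage under the Moser flow is the required set $U$.
\end{proof}

\section{Nodal Lagrangians under deformation of the symplectic form}\label{sec:main}

We first find the embedded Lagrangians to which Corollary \ref{cor:stable} applies.

\begin{lemma}\label{lem:surfaces}
Let $N$ be a regular neighborhood of a graded nodal Lagrangian $\bL$ with quiver $Q$.
\begin{enumerate}
\item Every element of the Weyl group is induced on $H_2(N)$ by a symplectomorphism supported in the interior of $N$.
\item If $Q$ is tame, every root is a multiple of the class of an embedded graded Lagrangian sphere or torus in the interior of $N$.
\item If $Q$ is wild, the interior of $N$ contains a closed connected embedded graded Lagrangian of genus at least two.
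\end{enumerate}
\end{lemma}

\begin{proof}
A loop-free vertex corresponds to an embedded sphere, whose Dehn twist acts by the simple reflection. This proves (1), and also (2) for real roots. By Lemma \ref{lem:normal}, the class $\delta$ is represented by a smooth fiber near $C$ in the model of Section \ref{subsec:models}.

For (3), recall that Lagrangian surgery at a double point of degree one preserves gradability \cite{Sei00}. Surgery at all double points of a graded nodal Lagrangian thus gives a connected embedded graded surface. Its genus is the first Betti number of the quiver. This settles the case $b_1(Q)\ge2$.

Suppose that $b_1(Q)\le1$. Then $Q$ properly contains an extended Dynkin subquiver $Q_0$, which we take to be the cycle if there is one. There is a loop-free vertex $v\notin Q_0$ joined to $Q_0$ by exactly one arrow.

By Lemma \ref{lem:normal}, identify a neighborhood of the part of $\bL$ belonging to $Q_0$ with its elliptic model, in such a way that $L_v$ meets it in a holomorphic disc. This disc covers the base with some degree $n\ge1$, and is branched only over the origin. Two nearby smooth fibers $F_1,F_2$ each meet $L_v$ transversally in $n$ points of degree one. So $F_1\cup F_2\cup L_v$ is a graded nodal Lagrangian whose quiver has first Betti number $2n\ge2$. Now apply the previous case.
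\end{proof}

\begin{thm}\label{thm:main}
Let $\bL=\bigcup_vL_v$ be a graded nodal Lagrangian with quiver $Q$ in a closed symplectic four-manifold $(X,\omega)$. Let $\sigma$ be a closed two-form on $X$, and put $\lambda_v=\int_{L_v}\sigma$.
\begin{enumerate}
\item If $\Pi(Q)^\lambda$ has a nonzero bounded representation, then for each compact neighborhood $N$ of $\bL$ there is $s_0>0$ such that $N$ is heavy in $(X,\omega+s\sigma)$ for $|s|<s_0$.
\item Otherwise, there are a compact neighborhood $N$ of $\bL$ and $s_0>0$ such that $N$ is not heavy in $(X,\omega+s\sigma)$ for $0<|s|<s_0$.
\end{enumerate}
The first case occurs exactly when $Q$ is wild or $\lambda$ vanishes on a root. If $Q$ is wild, each compact neighborhood of $\bL$ is heavy for all symplectic forms sufficiently $C^0$-close to $\omega$.
\end{thm}

\begin{proof}
The description of the two cases is Theorem \ref{thm:alg}. If $Q$ is wild, apply Lemma \ref{lem:surfaces}(3) and Corollary \ref{cor:stable}(1). If $Q$ is tame and $\lambda$ vanishes on a root, apply Lemma \ref{lem:surfaces}(2) and Corollary \ref{cor:stable}(2).

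It remains to treat tame $Q$ when $\lambda$ vanishes on no root. By \eqref{eq:dominant}, a Weyl conjugate of $\lambda$ equals $\pm\lambda'$, where $\lambda'$ has positive entries. By Lemma \ref{lem:normal}, identify a regular neighborhood $N_0$ of $\bL$ with a neighborhood of $C$ in its model. We may assume that $N_0$ carries the form $\eta$ of Proposition \ref{prop:tame} with periods $\lambda'$.

Fix a neighborhood $N'\Subset N_0$ of $\bL$, and let $N_1$ be as in that proposition for both signs of $\Omega$. Let $N$ be a compact regular neighborhood of $\bL$ in the interior of $N_1$.

By Lemma \ref{lem:surfaces}(1), there is a symplectomorphism $\psi$ of $(X,\omega)$, supported in $N$, such that $\psi^*\sigma$ has periods $\pm\lambda'$. Since $\psi(N)=N$, we may replace $\sigma$ by $\psi^*\sigma$. Then $\sigma=\pm\eta+d\gamma$ on $N_0$. Let $\chi$ be a cutoff supported in $N_0$ and equal to $1$ on $N'$, and put
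\[
\omega_s'=\omega+s\big(\sigma-d(\chi\gamma)\big).
\]
Moser's argument gives a symplectomorphism $(X,\omega+s\sigma)\to(X,\omega_s')$ within $O(s)$ of the identity. For small $s$ it takes $N$ into $N_1$.

On $N'$ we have $\omega'_s=\re\Omega\pm s\eta$, which is either $\re\Omega+|s|\eta$ or $-(\re(-\Omega)+|s|\eta)$. By Proposition \ref{prop:tame}, for small $s\ne0$ the set $N_1$ lies in a rotating graded open subset of $(X,\omega'_s)$. By Proposition \ref{prop:rot}, $N$ is not heavy.
\end{proof}

\section{Application to magnetic disc bundles and K3 surfaces}\label{sec:K3}

\subsection{The exact threshold}
Let $\Sigma$ be a closed connected oriented hyperbolic surface with area form $dA$, and let $\sigma=b\,dA$ with $b>0$. The level $Y=\{|p|=b\}$ is Ma\~n\'e's critical level. Its characteristic flow is the horocycle flow, which is minimal; see \cite[Section 5.2]{CFP10}.

For each point at infinity of the hyperbolic plane, the form $b\,dx/y$ in a half-plane model centered at that point is a primitive of $\sigma$ of constant norm $b$. Its graph is Lagrangian for $\omega_\sigma$. These graphs descend to a Lagrangian foliation of $Y$. Its leaves are unions of characteristics, and hence are dense.

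\begin{thm}\label{thm:mane}
Let $(D_R,\omega_\sigma)\subset(X,\omega)$ be a graded embedding with $R>b$. For $0\le a\le R$, the set $D_a$ is heavy if and only if $a\ge b$. Moreover $Y$ is heavy, and every proper closed subset of $Y$ is displaceable.
\end{thm}

\begin{proof}
The primitives above give \eqref{eq:iso}. So $D_a$ is heavy for $a\ge b$, by Proposition \ref{prop:heavy}.

On $U=\{|p|<b\}$, the flow of $|p|^2/2$ is periodic, with period $2\pi/\sqrt{b^2-|p|^2}$. Hence $\mu=b-\sqrt{b^2-|p|^2}$ generates a circle action; compare \cite{Bim23}. This action fixes $\Sigma$ and has weight $\pm1$ on its normal bundle. The Maslov index of its orbits is constant on the connected set $U$, so $U$ is rotating. By Proposition \ref{prop:rot}, $D_a$ is not heavy for $a<b$.

Let $0\le F\le1$ be a function of $|p|$ which equals $1$ near $Y$ and is supported in a thin neighborhood of $Y$. Choose a function $G\ge0$ of $|p|$, with compact support in $U$, such that $F+G\ge1$ on $D_b$. Then
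\[
1\le\zeta(F+G)\le\zeta(F)+\zeta(G)\le\zeta(F).
\]
For any $H$ and $\varepsilon>0$, we have $H\ge\min_YH-\varepsilon+K(F-1)$ for a suitable such $F$ and some $K>0$. Thus $\zeta(H)\ge\min_YH$, and $Y$ is heavy.

Let $Y'\subset Y$ be a proper closed subset, and let $\phi_t$ be the horocycle flow. Choose a nonzero smooth function $g\ge0$ on $Y$ which vanishes on $Y'$. By minimality, $g_T=\frac1T\int_0^Tg\circ\phi_t\,dt$ is everywhere positive for large $T$. The function
\[
f=\frac1T\int_0^T(T-t)\,g\circ\phi_t\,dt
\]
has derivative $g_T-g$ along the flow, which is positive on $Y'$. So the Hamiltonian vector field of an extension of $f$ is transverse to $Y$ along $Y'$. Its flow moves $Y'$ off $Y$ for small positive times.
\end{proof}

\subsection{K3 surfaces with irrational K\"ahler class}
Call a class \emph{irrational} if it is not a real multiple of a rational class. We use two theorems of Entov and Verbitsky on K\"ahler forms on K3 surfaces.

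First, if $[\omega]$ is irrational, the orbit of $\omega$ under orientation-preserving diffeomorphisms is $C^\infty$-dense among the forms of the same volume which are K\"ahler for some complex structure. Such K\"ahler forms constitute an open subset of the space of symplectic forms. See \cite[Theorem 9.2]{EV16} and \cite[Section 1]{EV21}. Second, every Maslov-zero Lagrangian torus has nonzero homology class \cite[Theorem 1.1]{EV21}.

\begin{thm}\label{thm:K3}
Let $\omega$ be a K\"ahler form with irrational class on a K3 surface $X$, and let $g\ge2$. Then $X$ contains a heavy hypersurface $Y$, diffeomorphic to the unit tangent bundle of a surface of genus $g$, which is foliated by dense Lagrangian leaves and whose proper closed subsets are displaceable. It can be chosen to bound a disc bundle of arbitrarily small volume.

If no nonzero integral class has zero area, then $X$ contains no closed embedded graded Lagrangian.
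\end{thm}

\begin{proof}
Choose a complex structure on $X$ with a smooth curve $\Sigma$ of genus $g$, and scale its holomorphic symplectic form so that $\omega_0=\re\Omega$ has the same volume as $\omega$. By hyperk\"ahler rotation, $\omega_0$ is K\"ahler for another complex structure. The curve $\Sigma$ is a graded Lagrangian for $\omega_0$. Fix a hyperbolic metric on $\Sigma$ and a Weinstein neighborhood $D_{2R}$.

By density, we may pull back $\omega$ by a diffeomorphism so that it is arbitrarily close to $\omega_0$ and has nonzero period on $\Sigma$. Orient $\Sigma$ so that this period is $b\int_\Sigma dA$ with $b>0$. Then $b$ is arbitrarily small, and $\omega-\omega_{b\,dA}$ has a small primitive on $D_{2R}$. Moser's argument gives a graded embedding of $(D_R,\omega_{b\,dA})$ in $(X,\omega)$. Theorem \ref{thm:mane} now applies, and the volume of $D_b$ is $O(b^2)$.

Under the last hypothesis, a closed connected oriented Lagrangian is null-homologous. Its Euler characteristic is therefore zero, so it is a torus. By the second theorem of Entov and Verbitsky, it cannot be graded.
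\end{proof}

\end{document}
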